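\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\theoremstyle{remark}
\newtheorem{Rq}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\SOL}{SOL}
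\DeclareMathOperator{\diam}{diam}

\title[Asymptotic cones and N\"obeling spaces]{Asymptotic cones of solvable Lie groups and N\"obeling spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the asymptotic cones of a large class of solvable Lie groups up to homeomorphism. Suppose that the exponential radical has codimension $k$, and that the origin lies in the convex hull of the weights but not of any $k$ of them. Then every asymptotic cone is the $k$-dimensional N\"obeling space of weight continuum. For $k=1$ the SOL obstruction is enough, so that the one-dimensional cones of connected Lie groups fall into exactly three homeomorphism types.

The bi-Lipschitz type is much finer. We determine which one-dimensional cones are bi-Lipschitz equivalent to that of SOL, and we classify the cones of abelian-by-abelian groups. These results answer questions of Cornulier, and a question of Velut for the above class of groups.
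\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivations}

The asymptotic cones $\Cone_\omega(G)$ of a connected Lie group $G$, indexed by the non-principal ultrafilters $\omega$, are quasi-isometry invariants up to bi-Lipschitz homeomorphism. They are Carnot groups if $G$ is nilpotent, real trees if $G$ is negatively curved, and Euclidean buildings if $G$ is semisimple. We would like to know what they are for other groups.

Cornulier computed their dimension \cite{Cor08}. For abelian-by-nilpotent groups he also described them by means of products of trees \cite{Cor08,Cor14}. Burillo found the fundamental group of the Hawaiian earring inside that of the cone of $\SOL$ \cite{Bur}. Velut \cite{Vel} recently extended this to all groups with the SOL obstruction of Abels and Cornulier--Tessera \cite{CT}. These works leave the following questions.
\begin{enumerate}
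\item[(a)] (Cornulier \cite[Chapter 1]{Cor14}.) If a one-dimensional cone of a Lie group is not a tree, is it homeomorphic, or bi-Lipschitz equivalent, to the cone of $\SOL$? This was open even for the extension of $\SOL$ whose exponential radical is the Heisenberg group.
\item[(b)] (Cornulier \cite[Chapter 1]{Cor14}.) Do the groups $\R^4\rtimes\R^2$ have infinitely many different cones?
\item[(c)] (Velut \cite{Vel}.) Let $k$ be minimal such that $0$ is in the convex hull of $k+1$ principal weights. Are the homotopy and homology groups of degree $k$ of the cone very large?
\end{enumerate}
Our approach is to identify the space itself. We answer both forms of (a), the bi-Lipschitz form of (b), and (c) for the groups of Theorem \ref{thm:main}.

\subsection{Main results}

Every connected Lie group is quasi-isometric to a real triangulable group \cite[Lemma 3.A.1]{CT}. Let $G$ be triangulable, let $R$ be its exponential radical, and let $\rr$ be the Lie algebra of $R$. The \emph{weights} of $G$ are the elements of $\mathrm{Hom}(G/R,\R)$ given by the diagonal entries of the action on $\rr$. We write $\rr_\alpha$ for the generalized weight spaces of a Cartan subgroup. The weights occurring in $\rr/[\rr,\rr]$ are called \emph{principal}. They are nonzero, and every weight is a sum of principal weights.

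Let $\cc=2^{\aleph_0}$. We denote by $\nu^k_\cc$ the \emph{N\"obeling space} of dimension $k$ and weight $\cc$, constructed by Chigogidze and Valov \cite{CV}; see Section \ref{sec:nob}. It is the non-separable analogue of the set of points of $\R^{2k+1}$ with at most $k$ rational coordinates.

\begin{Thm}\label{thm:main}
Let $G$ be a real triangulable group and $k=\dim G/R$. Assume that $0$ lies in the convex hull of the weights. If $k\geq2$, assume also that it does not lie in the convex hull of $k$ or fewer weights. Then $\Cone_\omega(G)$ is homeomorphic to $\nu^k_\cc$ for every $\omega$.
\end{Thm}

For $k=1$ the hypothesis is exactly the SOL obstruction.

\begin{Cor}\label{cor:one}
Every one-dimensional asymptotic cone of a connected Lie group is homeomorphic to the line, to the universal real tree of valency $\cc$, or to the N\"obeling curve $\nu^1_\cc$.
\end{Cor}

\begin{Cor}\label{cor:univ}
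Let $G$ be as in Theorem \ref{thm:main}. Every completely metrizable space of dimension $\leq k$ and weight $\leq\cc$ embeds as a closed subset of $\Cone_\omega(G)$. It is a retract if it is $(k-1)$-connected and locally $(k-1)$-connected. In particular the $k$-dimensional Hawaiian earring is a retract, so for $k\geq 2$ both $\pi_k$ and $\mathrm H_k$ of the cone contain $\Z^\N$. The lower homotopy groups vanish.
\end{Cor}

\begin{Ex}
Theorem \ref{thm:main} applies to the following groups.
\begin{enumerate}
\item The groups $\SOL_\alpha$ and $\mathrm{Osc}_\alpha=\mathrm{Heis}_3\rtimes_{(1,-\alpha,1-\alpha)}\R$ of \cite{Vel}, with $\alpha>0$ and $k=1$.
\item The polycyclic groups $\mathcal O_K\rtimes\mathcal O_K^\times$, where $K$ is a number field of unit rank $k\geq 1$. Such a group is quasi-isometric to a triangulable group whose $k+1$ weights are the vertices of a simplex around $0$.
\item Generic horospheres in a symmetric space $N\rtimes\widehat A$ of rank $k+1\geq2$. Precisely, these are the groups $N\rtimes\ker\lambda$, where $\lambda$ is a positive combination of the simple roots lying in the span of no $k$ roots.
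\end{enumerate}
In (3), the cone of the horosphere only depends on the rank. By contrast, if the continuum hypothesis fails, an absolutely simple Lie group of rank at least $2$ has $2^\cc$ non-homeomorphic cones \cite{KSTT}.
\end{Ex}

The bi-Lipschitz type retains much of what the topology forgets. By the \emph{rays} of $G$ we mean the half-lines spanned by its nonzero weights.

\begin{Thm}\label{thm:lip}
Let $G,G'$ be real triangulable groups such that $G/R$, $G'/R'$ and $R'$ are abelian. A cone of $G$ is bi-Lipschitz equivalent to a cone of $G'$ if and only if both of the following hold:
\begin{enumerate}
\item[(i)] $[\rr_\alpha,\rr_\beta]=0$ whenever $\alpha,\beta$ are nonzero weights on different rays;
\item[(ii)] some linear isomorphism $G/R\to G'/R'$ identifies the two sets of rays.
\end{enumerate}
\end{Thm}

The ``if'' part is essentially Cornulier's \cite{Cor14}; the converse is new.

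\begin{Cor}\label{cor:lip}
\begin{enumerate}
\item Suppose that $\dim G/R=1$ and that $G$ has the SOL obstruction. Then its cones are homeomorphic to the cone of $\SOL$. They are bi-Lipschitz equivalent to it if and only if the positive and negative weight spaces commute, which fails for $\mathrm{Osc}_\alpha$.
\item The groups $\R^4\rtimes\R^2$ with weights $(1,0)$, $(0,1)$, $(-1,-1)$, $(-1,-t)$, for $t>1$, have homeomorphic cones of continuum many bi-Lipschitz types.
\end{enumerate}
\end{Cor}

\subsection{Sketch of proof}

The cone is a union of flats, and finitely many flats always lie in the orbit of one flat under a nilpotent $\Q$-group. We shell this orbit, one flat at a time, along a central series. Each new flat is attached along a union of half-spaces, and the condition on the weights forces it to contribute at most a $k$-cell. The use of such half-spaces goes back to Bieri--Strebel and \AA berg \cite{Abe}.

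The main point is that the shelling survives the removal of a neighbourhood of any family of fewer than $\cc$ flats. So spheres can be filled while avoiding such a family, and the cone satisfies the axioms of a N\"obeling space.

We then need these axioms to determine the space. In the separable case this is a theorem of Nag\'orko \cite{Nag}, Levin \cite{Lev} and Ageev \cite{Age}, modelled on work of Toru\'nczyk \cite{Tor} and Bestvina \cite{Bes}. For uncountable weight it is conjectured in \cite{BN}. Having no published proof to quote, we include one. It combines Whitehead's cell trading with the idea of improving the connectivity of fibres one dimension at a time, due to \v Cernavskii, Walsh and Bestvina; see \cite{BFM}.

Theorem \ref{thm:lip} uses coarse differentiation in the spirit of Eskin, Fisher and Whyte \cite{EFW}. The cone has no volume, so we average with an invariant mean on a nilpotent group.

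\subsection{Outline of the paper}
Section \ref{sec:prelim} gives coordinates on the cone and some topological background. Section \ref{sec:setup} reduces Theorem \ref{thm:main} to two statements, proved in Sections \ref{sec:fill} and \ref{sec:unique}. Section \ref{sec:lip} proves Theorem \ref{thm:lip} and only depends on Section \ref{sec:coord}.

\subsection{Open questions}
For $k\geq2$ we do not classify the cones when $0$ is in the convex hull of $k$ weights, nor when it is outside the convex hull of all weights. Is every $k$-dimensional, $(k-1)$-connected, non-contractible cone of a Lie group a N\"obeling space? Also, how many bi-Lipschitz types of one-dimensional cones are there?

\section{Preliminaries}\label{sec:prelim}

Maps are continuous and polyhedra are compact. We write $x\lesssim y$ for $x\leq Cy$, and $x\simeq y$ if also $y\lesssim x$. In Sections \ref{sec:nob} and \ref{sec:unique} the constant $C$ depends only on $k$. Elsewhere it may depend on the groups, and in Section \ref{sec:lip} on the map under study.

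\subsection{The cone in coordinates}\label{sec:coord}

Assume that $G/R$ is abelian. By \cite[Theorem 1.2]{Cor11}, the cones of $G$ are bi-Lipschitz equivalent to those of the semidirect product $R\rtimes G/R$ defined by the diagonalizable part of the action. So we may assume that $G=U\rtimes A$, where $U=R$, $A=\R^k$, $\uu=\bigoplus\uu_\alpha$, and $a\in A$ acts on $\uu_\alpha$ by $e^{\alpha(a)}$. Up to an additive constant, the length of $ua$ is comparable to $|a|+\log(1+\|\log u\|)$ \cite[Theorem 6.B.2]{CT}.

Let $\RR$ be the ring of real sequences of at most exponential growth, and let $\UU=\exp(\uu\otimes\RR)$. For $x$ in $\RR$ or in $\uu\otimes\RR$, put
\[
v(x)=\lim_\omega\tfrac1n\log\|x_n\|\in[-\infty,\infty).
\]
Then $v(x+y)\leq\max(v(x),v(y))$, and $v$ is unchanged by nonzero real scalars. Hence $v$ takes finitely many values on any finite-dimensional $\Q$-subspace. Elements of $\uu_\alpha\otimes\RR$, and their exponentials, are called \emph{homogeneous} of weight $\alpha$. For $u\in\UU$, let $v_\alpha(u)$ be the value of $v$ on the component of weight $\alpha$ of $\log u$.

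Every point of $X=\Cone_\omega(G)$ is the class $(u,a)$ of a sequence $(u_n\cdot na)$ with $u\in\UU$ and $a\in A$. The length estimate gives
\begin{equation}\label{eq:dist}
d\big((u,a),(u',a')\big)\simeq|a-a'|+\max_\alpha\big(v_\alpha(u^{-1}u')-\alpha(a)\big)_+ .
\end{equation}
The sets $uA=\{(u,a):a\in A\}$ are the \emph{flats}. Two flats $uA$ and $u'A$ coincide exactly over the convex set defined by the inequalities $\alpha\geq v_\alpha(u^{-1}u')$. Left translations act transitively on $X$ by isometries and permute the flats. A map to $X$ is \emph{polyhedral} if its image lies in finitely many flats.

\subsection{N\"obeling spaces}\label{sec:nob}

Fix $k\geq1$ and an infinite cardinal $\kappa$.

\begin{Def}
A \emph{N\"obeling space} is a nonempty completely metrizable space $X$ such that:
\begin{enumerate}
\item[(N1)] $X$ has covering dimension $\leq k$ and weight $\leq\kappa$;
\item[(N2)] $X$ is $(k-1)$-connected and locally $(k-1)$-connected;
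\item[(N3)] given an open cover of $X$ and at most $\kappa$ maps from polyhedra of dimension $\leq k$ to $X$, there are maps close to them with respect to the cover whose images form a discrete family.
\end{enumerate}
\end{Def}

Chigogidze and Valov \cite{CV} construct a completely metrizable space $\nu^k_\kappa$ satisfying (N1) and (N2), with the following property. Every map to $\nu^k_\kappa$ from a completely metrizable space satisfying (N1) can be approximated by closed embeddings. In particular $\nu^k_\kappa$ satisfies (N3).

Call a metric \emph{adapted} if it is bounded and every sphere of dimension $<k$ bounds a disc of diameter at most $16$ times its own.

\begin{Lem}
On a metrizable space satisfying \textup{(N2)}, every bounded continuous pseudometric $\rho$ is dominated by a compatible adapted metric.
\end{Lem}
\begin{proof}
We may assume that $\rho$ is a compatible metric bounded by $1$. Choose open covers $\mathcal V_n$ of $\rho$-mesh $\leq2^{-n}$, with $\mathcal V_0$ trivial, as follows: the star of each member of $\mathcal V_{n+1}$ lies in a member of $\mathcal V_n$, in which its spheres of dimension $<k$ contract. The metrization lemma gives a metric for which members of $\mathcal V_n$ have diameter $\leq2^{-n}$, and points at distance $<2^{-n}$ share a member of $\mathcal V_{n-1}$. Four times this metric works.
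\end{proof}

A metric space $M$ is a closed subset of its Arens--Eells normed space $V$, and $1$-Lipschitz maps extend to $1$-Lipschitz affine maps between these spaces. The next lemma is standard.

\begin{Lem}\label{lem:ret}
Let $M\subset V$ have an adapted metric, and let $Z$ be metrizable of dimension $\leq k$.
\begin{enumerate}
\item For every $u:Z\to V$ there is $u':Z\to M$ with $\|u'-u\|\lesssim d(u,M)$ pointwise.
\item Two maps $u,u'$ from a polyhedron of dimension $<k$ to $M$ are homotopic, with the track of each point $z$ of diameter $\lesssim d(u(z),u'(z))$.
\item Given $u:Z\to M$, any map from a closed subset of $Z$ to $M$ which is $\eta$-close to $u$ extends to a map $C\eta$-close to $u$.
\end{enumerate}
\end{Lem}
\begin{proof}
For (1), take a locally finite open cover of $\{d(u,M)>0\}$, of order $\leq k+1$, by sets on which $u$ varies by less than $d(u,M)/10$. Send each vertex of the nerve to an almost nearest point of $M$. Extend over the skeleta by adaptedness, and compose with the canonical map to the nerve. For (2) and (3), apply (1) to the linear homotopy, or to an extension given by Dugundji's theorem.
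\end{proof}

We call $u'$ in (1) a \emph{retraction} of $u$. By (N3) and (3), the maps from a polyhedron of dimension $\leq k$ that separate two given disjoint subpolyhedra form a dense open set. By Baire's theorem, \emph{the maps in \textup{(N3)} can be taken to be embeddings}.

\begin{Def}
A map $p:M'\to M$ to a metric space is \emph{$(i,\eps)$-soft} if the following holds. For every polyhedral pair $(K,L)$ with $\dim K\leq i$, and all maps $\psi:L\to M'$ and $\phi:K\to M$ with $p\psi=\phi|_L$, there is an extension $\tilde\psi$ of $\psi$ to $K$ with $d(p\tilde\psi,\phi)\leq\eps$. We say \emph{$\eps$-soft} when $i=k$.
\end{Def}

A regular neighbourhood of $L$ is the mapping cylinder of a map to $L$ from a polyhedron of dimension $<i$. So, up to an arbitrarily small error, we may assume that $\dim L<i$ and that $L$ has a \emph{collar} in $K$ along which $\phi$ is constant. Homotopies of $\psi$ or $\phi|_L$ can be inserted in the collar. Thus if the metric of $M$ is adapted, $i\leq k$, and only $d(p\psi,\phi|_L)\leq\eta$, there is still an extension with error $\leq\eps+C\eta$. In particular, a map $\eta$-close to $p$ is $(i,\eps+C\eta)$-soft.

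\begin{Lem}\label{lem:lift}
Let $p:M'\to M$ be $\eps$-soft, both metrics being adapted, and let $Z$ be metrizable of dimension $\leq k$. For every $\phi:Z\to M$ there is $\psi:Z\to M'$ with $d(p\psi,\phi)\lesssim\eps$. If $p$ is $1$-Lipschitz and $\psi_0$ is given on a closed subset $B$ with $d(p\psi_0,\phi)\leq\eps$, then $\psi$ can be taken arbitrarily close to $\psi_0$ on $B$.
\end{Lem}
\begin{proof}
Define $\psi$ on the nerve of a fine locally finite cover of order $\leq k+1$, by induction on skeleta. On simplices all of whose vertices meet $B$, use values of $\psi_0$ and adaptedness. On the others, use softness.
\end{proof}

\section{Setup of proof}\label{sec:setup}

\begin{Thm}\label{thm:axioms}
Under the hypotheses of Theorem \ref{thm:main}, $\Cone_\omega(G)$ is a N\"obeling space with parameters $k$ and $\kappa=\cc$.
\end{Thm}

\begin{Thm}\label{thm:unique}
Two N\"obeling spaces with the same parameters $k,\kappa$ are homeomorphic.
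\end{Thm}

These imply Theorem \ref{thm:main}. We now deduce the corollaries.

The cone of a triangulable group has dimension $\dim G/R$ \cite{Cor08}. If this is $1$, there are three cases: $G=\R$; all principal weights have the same sign; or Theorem \ref{thm:main} applies. In the second case $G$ is negatively curved and its cone is the universal tree \cite{DP}. This proves Corollary \ref{cor:one}.

Corollary \ref{cor:univ} follows from the universality of $\nu^k_\cc$, Lemma \ref{lem:ret}, and the computation of the homotopy and homology of Hawaiian earrings in \cite{EK}. Corollary \ref{cor:lip} follows from Theorems \ref{thm:main} and \ref{thm:lip}, since in its second part the four weights span lines with cross-ratio $t$.

\begin{Rq}
If $R$ and $G/R$ are abelian, the hypothesis of Theorem \ref{thm:main} is also necessary. If $0$ is outside the convex hull of the weights, the cone is contractible \cite{Cor14}. If a minimal positive relation involves $j+1\leq k$ weights, the cone retracts onto that of a group $\R^{j+1}\rtimes\R^j$, which is $\nu^j_\cc$. Its $\pi_j$ is then nontrivial.
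\end{Rq}

\section{Filling spheres in the cone}\label{sec:fill}

Let $G$ be as in Theorem \ref{thm:main}. Since weights are sums of principal weights, $0$ is in the convex hull of the latter. By Carath\'eodory's theorem and the hypothesis, there are distinct principal weights $\alpha_0,\dots,\alpha_k$ spanning a $k$-dimensional space, with
\[
\textstyle\sum_i c_i\alpha_i=0,\qquad c_i>0.
\]
In particular $G/R$ is abelian, and we use the notation of Section \ref{sec:coord}.

\subsection{Avoiding a small family of flats}

Choose a nonzero linear form on $\uu$ which vanishes on $[\uu,\uu]$ and on every $\uu_\alpha$ with $\alpha\neq\alpha_i$. It defines a homomorphism $\pi_i:\UU\to\RR$. For a nonempty set $\Sigma\subset\UU$, put
\[
\rho_i(u)=\inf_{w\in\Sigma}v\big(\pi_i(u)-\pi_i(w)\big),\qquad
\delta_\Sigma(u,a)=\sum_ic_i\max\big(\rho_i(u),\alpha_i(a)\big).
\]
By \eqref{eq:dist}, each maximum is a well-defined Lipschitz function on $X$, with constant independent of $\Sigma$. The function $\delta_\Sigma$ is nonnegative, and it vanishes on the flats $wA$ with $w\in\Sigma$.

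\begin{Prop}\label{prop:fill}
Let $|\Sigma|<\cc$, $\eps>0$ and $0\leq\eta\leq\eps$. With constants independent of $\Sigma$:
\begin{enumerate}
\item every point of $X$ is at distance $\lesssim\eps$ from a point where $\delta_\Sigma\geq\eps$;
\item every polyhedral sphere in $\{\delta_\Sigma\geq\eta\}$, of dimension $<k$ and diameter $\leq\eps$, bounds a polyhedral disc in $\{\delta_\Sigma\geq\eta\}$ of diameter $\lesssim\eps$.
\end{enumerate}
\end{Prop}

\begin{proof}
A left translation turns $\delta_\Sigma$ into a function of the same kind. So we may assume that the sphere passes through $(1,0)$. For (1), we treat the point as a constant sphere, with $\eta=0$.

\smallskip
\emph{Step 1: a rational subcomplex.}
Cover the sphere by finitely many flats $uA$, each of which meets it. Let $\mathcal S$ be the set of homogeneous components of the elements $\log u$. By \eqref{eq:dist} they satisfy $v\lesssim\eps$. If $k=1$, some may have weight zero. As $\uu$ is generated by its nonzero weight spaces, each of these is a sum of iterated brackets of homogeneous elements of nonzero weight with $v\lesssim\eps$. We replace it in $\mathcal S$ by those elements.

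Let $H=C_0\eps$, with $C_0$ large enough that $v<H$ on $\mathcal S$. Choose $X_i\in\uu_{\alpha_i}$ on which the $i$-th linear form equals $1$. For each $w\in\Sigma$, at most one real $\mu$ satisfies $v(\mu e^{nH}-\pi_i(w))<H$. Since $|\Sigma|<\cc$, there is a real $\lambda_i\neq0$ of which no nonzero rational multiple is such a $\mu$. Put $\xi_i=\lambda_ie^{nH}X_i$.

Let $\lf$ be the Lie algebra over $\Q$ generated by $\mathcal S$ and $\xi_0,\dots,\xi_k$, and let $\Gamma=\exp\lf$. Then $\lf$ is finite-dimensional and graded by the weights, and its homogeneous elements satisfy $v\lesssim\eps$. For $u\in\Gamma$, we can write $\pi_i(u)$ uniquely as $\chi_i(u)\lambda_ie^{nH}$ plus a term with $v<H$, where $\chi_i(u)\in\Q$. Each $\chi_i$ is a homomorphism, and by the choice of $\lambda_i$,
\begin{equation}\label{eq:mark}
\chi_i(u)\neq0\ \Longrightarrow\ \rho_i(u)\geq H.
\end{equation}

Let $Y$ be the union of the flats $uA$ for $u\in\Gamma$, with the weak topology. Put
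\[
\delta^H=\sum_ic_i\min\big(H,\max(\rho_i,\alpha_i)\big)\leq\delta_\Sigma,\qquad M=\{\delta^H\geq\eta\}\subset Y.
\]
At a point of the sphere, either $\delta^H=\delta_\Sigma$, or one term equals $c_iH$ and the others are $\geq-C\eps$. So $M$ contains the sphere if $C_0$ is large. By \eqref{eq:mark}, we have $\delta^H=H\sum c_i\geq\eps$ on every flat where no $\chi_i$ vanishes. This applies to $u_*=\exp\xi_0\cdots\exp\xi_k$, and the point $(u_*,0)$ proves (1).

We show in Steps 2--4 that $M$ is $(k-1)$-connected.

\smallskip
\emph{Step 2: a shelling.}
Choose a complete flag of graded ideals $\lf=\lf_0\supset\dots\supset\lf_{m+1}=0$, where $\lf_{i+1}$ is the common kernel of $\chi_0,\dots,\chi_i$ for $i\leq k$. Let $\beta_j$ be the weight of $\lf_j/\lf_{j+1}$. For $j>k$, let $\xi_j$ minimize $v$ among the elements of weight $\beta_j$ of $\lf_j\setminus\lf_{j+1}$. The elements $\xi_0,\dots,\xi_k$ have this property already, with $v(\xi_i)=H$.

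Every $u\in\Gamma$ can be written uniquely as
\[
u=u_*\exp(q_0\xi_0)\cdots\exp(q_m\xi_m),\qquad q_j\in\Q,
\]
and $q_i=\chi_i(u)-1$ for $i\leq k$. Well-order $\Q$ with $0$ as least element, and order $\Gamma$ lexicographically. The first flat is $u_*A$, which lies in $M$. Fix $u\neq u_*$, let $J=\{j:q_j\neq0\}$, and put
\[
P=\{a\in A:\beta_j(a)<v(\xi_j)\text{ for all }j\in J\}.
\]

We claim that $(u,a)$ lies in an earlier flat if and only if $a\notin P$. If $j\in J$ and $\beta_j(a)\geq v(\xi_j)$, the earlier element $u\exp(-q_j\xi_j)$ defines the same point. Conversely, let an earlier $u'$ define the same point, and let $j$ be the first index where the coordinates differ. Then $j\in J$ and $\log(u^{-1}u')\in\lf_j\setminus\lf_{j+1}$. So $\beta_j(a)\geq v_{\beta_j}(u^{-1}u')\geq v(\xi_j)$.

\smallskip
\emph{Step 3: attaching a flat.}
Assume $P\neq\emptyset$, and let $I=\{i\leq k:\chi_i(u)=0\}$. Then $I\subset J$, so $\alpha_i\leq H$ on $\overline P$ for $i\in I$. By \eqref{eq:mark}, the function $\delta^H(u,\cdot)$ agrees on $\overline P$ with
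\[
\varphi=\sum_{i\notin I}c_iH+\sum_{i\in I}c_i\max\big(\min(\rho_i(u),H),\alpha_i\big).
\]
This function is convex. It is non-increasing along every half-line contained in $\overline P$, because each $\alpha_i$ with $i\in I$ is. The flat $uA$ adds to $M$ the set $\overline P\cap\{\varphi\geq\eta\}$, attached along $\partial P\cap\{\varphi\geq\eta\}$.

Suppose first that $\varphi<\eta$ somewhere on $\overline P$, hence at a point $b\in P$. A half-line from $b$ that reaches $\{\varphi\geq\eta\}$ inside $\overline P$ stays in that set, by convexity. It also leaves $\overline P$, by monotonicity. So radial projection from $b$ deformation retracts the new part onto the attaching set.

Otherwise all of $\overline P$ is attached along $\partial P$. If $P$ is bounded, this is a $k$-cell. Suppose that $P$ is unbounded and $k\geq2$. Its recession cone $\{\beta_j\leq0,\ j\in J\}$ is not a linear subspace. Indeed, the $\beta_j$ would otherwise positively span a proper subspace, and $0$ would be in the convex hull of at most $k$ of them. Hence $\partial P$ is a deformation retract of $\overline P$.

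Compact subsets of $Y$ lie in finitely many flats. By transfinite induction, $M$ is $(k-1)$-connected if $k\geq2$.

\smallskip
\emph{Step 4: the case $k=1$.}
Here a zero weight may give $P=A$, in which case $\chi_0(u)=\chi_1(u)=1$. Otherwise $P$ is an interval or a half-line, and Step 3 joins each new point of $M$ to an earlier flat. So it remains to join $u_*A$ to $u_*\gamma A$ inside $M$, for $\gamma\in\Gamma_0=\ker\chi_0\cap\ker\chi_1$.

The group $\Gamma$ is generated by the elements $\exp(q\xi)$, with $q\in\Q$ and $\xi\in\mathcal S\cup\{\xi_0,\xi_1\}$. Consider the elements of $\Gamma_0$ represented by a word in these generators all of whose prefixes satisfy $|\chi_0|,|\chi_1|<1$. They form a subgroup $\Gamma_1$. It contains the generators coming from $\mathcal S$, and the iterated commutators of generators with small $q$. By multilinearity, these commutators generate each quotient of the lower central series of $\Gamma$ after the first. So $\Gamma_1$ contains $[\Gamma,\Gamma]$, and $\Gamma_1=\Gamma_0$.

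The prefixes $\gamma'$ of such a word give flats $u_*\gamma'A$ contained in $M$. Consecutive ones meet, because the generators have nonzero weight. Hence $M$ is connected.

\smallskip
\emph{Step 5: the diameter.}
We now have a polyhedral filling in $M$. Choose $T\simeq\eps$ which bounds $H$, the values of $v$ on homogeneous elements of $\lf$, and all weights along the sphere. For $a\in A$, let $r(a)$ be the point of least norm of
\[
Q(a)=\{b\in A:\beta(b)\geq\min(\beta(a),T)\text{ for every weight }\beta\}\ni a.
\]
Hoffman's lemma \cite{Hof} bounds the distance to a nonempty set defined by fixed linear forms by a constant times the violation of the inequalities. It shows that $|r(a)|\lesssim T$ and that $r$ is continuous. If all weights are $\leq T$ at $a$, then $Q(a)=\{a\}$, since the weights positively span.

So $(u,a)\mapsto(u,r(a))$ is a well-defined self-map of $Y$ that fixes the sphere and does not decrease $\delta^H$. Its image has diameter $\lesssim\eps$ by \eqref{eq:dist}. Composing the filling with it proves (2).
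\end{proof}

\subsection{The N\"obeling axioms}

\begin{proof}[Proof of Theorem \ref{thm:axioms}]
The cone is complete, has cardinality $\cc$, and has dimension $k$ by \cite{Cor08}. This gives (N1).

For (N2), let $\psi$ be a sphere of dimension $<k$ in $X$. Triangulate the open ball with mesh tending to $0$ at the boundary. Send each vertex to the value of $\psi$ at a nearest boundary point. Extend over the skeleta by Proposition \ref{prop:fill}(2) with $\eta=0$. We get a continuous extension of $\psi$ of diameter $\lesssim\diam\psi$.

For (N3), choose a $1$-Lipschitz function $e:X\to(0,1]$ such that the balls $B(x,e(x))$ refine the given cover, and a small constant $\theta>0$. Index the maps $\phi_s:K_s\to X$ by ordinals $s<\cc$. We replace them inductively by polyhedral maps $\phi'_s$.

At stage $s$, let $\Sigma$ consist of $1$ and of labels for the flats used so far, so that $|\Sigma|<\cc$. Triangulate $K_s$ finely. By Proposition \ref{prop:fill}(1), move the image $x$ of each vertex by $\lesssim\theta e(x)$ to a point where $\delta_\Sigma\geq\theta e(x)$. Extend over each simplex by Proposition \ref{prop:fill}(2), taking for $\eta$ the least of the numbers $\theta e(x)$ at its vertices. Then
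\[
d(\phi'_s,\phi_s)\lesssim\theta\,e\circ\phi_s,\qquad \delta_\Sigma\circ\phi_s'\gtrsim\theta\,e\circ\phi'_s .
\]
For small $\theta$, the first estimate gives closeness with respect to the cover. By the second, each point $x$ of the new image is at distance $\gtrsim\theta e(x)$ from all earlier images. So the images form a discrete family.
\end{proof}

\section{Recognizing the N\"obeling space}\label{sec:unique}

In this section $X$ and $Y$ are N\"obeling spaces with parameters $k,\kappa$.

\subsection{Adding a free coordinate}

\begin{Lem}\label{lem:free}
Give $X$ an adapted metric $d$. Let $D$ be a bounded convex subset of a normed space, of weight $\leq\kappa$, and let $\eps>0$. There is $\tau:X\to D$ such that $(\id,\tau):X\to X\times D$ is $\eps$-soft.
\end{Lem}
\begin{proof}
First, for any adapted metric and any $\eta>0$, there is $\sigma:X\to D$ with the following property: every map $K\to X\times D$ with $\dim K\leq k$ is $\eta$-close to a map into the graph of $\sigma$. To see this, take a dense family of at most $\kappa$ such maps. Perturb their first coordinates to embeddings with discrete images. Define $\sigma$ on these images by the second coordinates, and extend it by Dugundji's theorem.

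Fix $m$ large and $\eta\ll\eps/m$. Choose such maps $\sigma_1,\dots,\sigma_m$ successively, using for $\sigma_j$ an adapted metric $d_j\geq d$ for which $\sigma_1,\dots,\sigma_{j-1}$ are $1$-Lipschitz. Put $\tau=\frac1m\sum\sigma_j$.

Let $(\phi,z):K\to X\times D$ satisfy $z=\tau\phi$ on $L$, and be constant along a collar $L\times[0,m+1]$ of $L=L\times\{0\}$. Define $z_j:K\to D$ to be $\sigma_j\phi$ on $L\times[0,m]$ and $z$ outside the collar, interpolating linearly in between. The average of the $z_j$ is $z$.

Put $\phi_0=\phi$, and define $\phi_j$ as follows. On $L\times[0,m-j]$ it equals $\phi$. Outside $L\times[0,m-j+1)$ it is $\eta$-close to $\phi_{j-1}$ for $d_j$, with $\|\sigma_j\phi_j-z_j\|\leq\eta$. On the band in between we interpolate by Lemma \ref{lem:ret}(2).

Then $d(\phi_m,\phi)\lesssim m\eta$, and $\|\sigma_j\phi_m-z_j\|\lesssim m\eta$ outside the interior of the $j$-th band. These interiors are disjoint, so $\|\tau\phi_m-z\|\leq Cm\eta+\diam(D)/m<\eps$.
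\end{proof}

\subsection{Absorbing cells}

Consider at most $\kappa$ maps $\phi_a:K_a\to M$ from polyhedra of dimension $\leq k$, and piecewise linear maps $\beta_a:K_a\to D_a$ to convex polytopes. The associated \emph{thickening} $E$ of $M$ is obtained by attaching the \emph{cells} $K_a\times D_a$, gluing $(\theta,\beta_a\theta)$ to $\phi_a\theta$. It deformation retracts onto $M$ along the fibres of the obvious projection $\pi:E\to M$.

The thickening is \emph{discrete} if the $\phi_a$ are embeddings with discrete images. A discrete thickening of $X$ is metrizable and satisfies (N2).

\begin{Lem}\label{lem:abs}
Let $E$ be a discrete thickening of $X$ with an adapted metric, and let $\eps>0$. There is an $\eps$-soft map $s:X\to E$ such that $\pi s$ is $\eps$-close to the inclusion.
\end{Lem}
\begin{proof}
View $K_a$ as a subset of $X$. Define $w_a$ on $E$ by $w_a(\theta,y)=y-\beta_a\theta$ on the $a$-th cell, and $w_a=0$ elsewhere. The cells are compact and form a discrete family. So, after rescaling the $D_a$ and choosing a large adapted metric $d$ on $X$, it is enough to obtain errors $\lesssim1$ in $\pi$ and in each $w_a$.

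Choose a discrete family of small metric neighbourhoods $O_a$ of the $K_a$, with retractions $\rho_a:\overline{O_a}\to K_a$. By Lemma \ref{lem:ret}(3) they extend to $r:X\to X$ with $d(r,\id)\lesssim1$. Let $C_1$ be the constant of Lemma \ref{lem:ret}(2). Choose $\chi_a:X\to[0,1]$, equal to $1$ on $K_a$ and supported well inside $O_a$, such that whenever $\chi_a(x)>0$ and $d(x',x)\leq C_1d(x,\rho_ax)$,
\begin{equation}\label{eq:chi}
x'\in O_a,\qquad\|\beta_a\rho_ax'-\beta_a\rho_ax\|\leq1,\qquad(\chi_a(x)-\chi_a(x'))\diam D_a\leq1.
\end{equation}
As $d(x,\rho_ax)\to0$ uniformly when $d(x,K_a)\to0$, we can take a function of $d(x,K_a)$ that decreases by small steps at widely separated scales.

Put $W_a(x,y)=\chi_a(x)(y-\beta_a\rho_ax)$, extended by $0$ for $x\notin O_a$. Let $\tau_a:X\to D_a$ be given by Lemma \ref{lem:free}, with a small precision and for an adapted metric $\geq d$ making $W_a$ $1$-Lipschitz in $x$. Define
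\[
s(x)=\big(\rho_ax,\ \beta_a\rho_ax+W_a(x,\tau_ax)\big)\ \text{ on }O_a,\qquad s=r\ \text{ elsewhere}.
\]
Then $\pi s=r$.

Let $\psi:L\to X$ and $\phi:K\to E$ satisfy $s\psi=\phi|_L$, with $\phi$ constant along a collar. Let $\phi_0:K\to X$ equal $\pi\phi$ outside the collar. On the collar, let it be the homotopy from $\psi$ to $r\psi$ given by Lemma \ref{lem:ret}(2). For $p\in K$, consider the convex set
\[
\{y\in D_a:\|W_a(\phi_0p,y)-w_a\phi p\|<3\}.
\]
It is nonempty. This is clear if $w_a\phi p=0$. Outside the collar it is also clear if $w_a\phi p\neq0$, since then $\chi_a\phi_0p=1$. On the collar, $w_a\phi p=W_a(x,\tau_ax)$ for a value $x$ of $\psi$, and \eqref{eq:chi} applies to $x'=\phi_0p$. A suitable point of the segment $[\beta_a\rho_ax',\tau_ax]$ then lies in the set. Moreover, the set contains $\tau_a\phi_0p$ if $p\in L$ or $\chi_a\phi_0p=0$.

Let $K_a'$ be a small polyhedral neighbourhood of $\phi_0^{-1}(\operatorname{supp}\chi_a)$ in $K$; only finitely many are nonempty. A partition of unity gives a continuous selection $z_a$ from these sets over $K'_a$, equal to $\tau_a\phi_0$ on $L\cap K_a'$ and on the frontier of $K'_a$. By softness of $(\id,\tau_a)$ we can perturb $\phi_0$ on $K'_a$, relative to these subsets and inside $O_a$, so that $\tau_a\phi_0$ becomes close to $z_a$. The result is the required extension of $\psi$.
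\end{proof}

We use the following remark twice. Suppose that $E'$ is obtained from $E$ by attaching polyhedra along subpolyhedra. Collapse thin neighbourhoods of the attaching sets. This deforms any map $K\to E'$, by an arbitrarily small homotopy, to one in \emph{normal form}. This means that $K$ is a union of subpolyhedra, one mapped to $E$ and the others lifted to attached polyhedra, meeting over the attaching sets.

\begin{Lem}\label{lem:two}
Let $E_1$ be a discrete thickening of $X$, let $E_2$ be any thickening of $E_1$, and let $\pi:E_2\to X$ be the projection. Let $\Theta$ map $E_2$ to a normed space, and let $\eps>0$. There is $s:X\to E_2$ with $\|\Theta\pi s-\Theta|_X\|\leq\eps$ and the following property. If $\dim K\leq k$, $\psi:L\to X$, $\Phi:K\to E_2$ and $s\psi=\Phi|_L$, then $\psi$ has an extension $\tilde\psi$ with $\|\Theta s\tilde\psi-\Theta\Phi\|\leq\eps$.
\end{Lem}
\begin{proof}
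Give $E_1$ an adapted metric dominating the truncated pseudometrics defined by $\Theta$ and $\Theta\pi$. Let $\eta\ll\eps$, and let $s_1:X\to E_1$ be the $\eta$-soft map of Lemma \ref{lem:abs}. Lift the attaching maps $\phi_a$ of $E_2$ approximately through $s_1$, and perturb the lifts to embeddings $\tilde\phi_a$ with discrete images. By Lemma \ref{lem:ret}(3), we can change $s_1$ by $\lesssim\eta$ so that $s_1\tilde\phi_a=\phi_a$. It remains $C\eta$-soft.

Let $E'$ be the discrete thickening of $X$ with the same cells as $E_2$, attached by the $\tilde\phi_a$. Extend $s_1$ by the identity on cells to $s':E'\to E_2$. This map has the stated lifting property with error $\lesssim\eta$. Indeed, put a lifting problem in normal form, using the same collapse in $E'$ and in $E_2$. The part in the cells lifts exactly, and the rest lifts by softness of $s_1$.

Finally take $s=s's_2$, where $s_2:X\to E'$ is given by Lemma \ref{lem:abs} for a large adapted metric on $E'$.
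\end{proof}

\subsection{Inverting a soft map}

\begin{Prop}\label{prop:inv}
Give $X$ and $Y$ adapted metrics, and let $g:Y\to X$ be $1$-Lipschitz and $\delta$-soft. For every $\eps>0$ there is an $\eps$-soft map $f:X\to Y$ with $d(gf,\id)\lesssim\delta$.
\end{Prop}

\begin{proof}
We may assume $\eps\leq\delta$, and it is enough to make $f$ $C\eps$-soft. Embed $Y$ in its Arens--Eells space $V$, and extend $g$ affinely to $V$.

\smallskip
\emph{Step 1: a first approximation.}
Apply Lemma \ref{lem:free} to the convex hull of $Y$. By Lemma \ref{lem:lift}, there is $j:Y\to X$ with $d(j,g)\lesssim\eps$ and $\|\tau j-\id\|\lesssim\eps$. Retract $\tau$ to $Y$ on the closure of $j(Y)$, and apply Lemma \ref{lem:lift} to $g$. This gives $F_0:X\to Y$ with
\[
d(gF_0,\id)\lesssim\delta,\qquad d(F_0j,\id)\lesssim\eps.
\]
In particular $F_0$ is $(0,C\eps)$-soft.

Call $F:X\to Y$ \emph{admissible} if it is homotopic to $F_0$ through maps $F_t:X\to V$ with $d(F_t,Y)\lesssim\eps$ and $\|gF_t-\id\|\lesssim\delta$. Let $1\leq i\leq k$, and let $F$ be admissible and $(i-1,\eps')$-soft with $\eps'\simeq\eps$. We construct an admissible $(i,C\eps)$-soft map. After $k$ such steps the proof is complete.

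\smallskip
\emph{Step 2: discs.}
Call $\psi:S^{i-1}\to X$ \emph{small} if $\diam F\psi\leq3\eps'$. Then $F\psi$ bounds a disc $\phi$ in $Y$ of diameter $\lesssim\eps$. We claim that $\psi$ bounds a disc $e$ such that $Fe$ is homotopic to $\phi$ relative to the boundary, by a homotopy $H$ satisfying
\begin{equation}\label{eq:H}
d(H,Y)\lesssim\eps,\qquad\diam gH\lesssim\delta.
\end{equation}

Take a homotopy $h$ from $\psi$ to $jF\psi$ with tracks of diameter $\lesssim\delta$. By admissibility, $Fj$ is homotopic to $\id_Y$ within $C\eps$ of $Y$, with tracks whose images under $g$ have diameter $\lesssim\delta$. Following $Fh$ by this homotopy gives a homotopy $\alpha$ from $F\psi$ to itself. Let $\phi'$ be a retraction to $Y$ of the disc formed by the reverse of $\alpha$ and by $\phi$. Let $e$ be $h$ followed by $j\phi'$. Then $Fe$ is homotopic to $\alpha$ followed by $\phi'$, hence to $\phi$, and \eqref{eq:H} holds.

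\smallskip
\emph{Step 3: the first thickening.}
Do this for a dense family of at most $\kappa$ small spheres. Perturb the discs to embeddings $e_a$ with discrete images, using an adapted metric on $X$ for which $F$ is $1$-Lipschitz. If the perturbation is fine enough, every small sphere is homotopic to some $\partial e_a$ with $F$-tracks of diameter $\leq\eps$.

View $T_a=D^i\times[0,1]$ as a cube. Adjusting the homotopies by $\lesssim\eps$, we get maps $H_a:T_a\to V$ satisfying \eqref{eq:H}. They equal $Fe_a$ on the bottom face, and send the other faces to a subset of $Y$ of diameter $\lesssim\eps$. Let $E_1$ be the discrete thickening obtained by attaching each $T_a$ along its bottom face by $e_a$. Let $\Theta:E_1\to V$ be $F$ on $X$ and $H_a$ on $T_a$.

Put $Z=X\cup\bigcup_a\partial T_a$. We claim that $\Theta:Z\to Y$ is $(i,C\eps)$-soft. Given a lifting problem with $\dim L<i$, push $\psi$ off the new $i$-cells, and adjust $\phi$ in a collar to match. This costs $\lesssim\eps$. Now triangulate $K$ finely and lift its $(i-1)$-skeleton through $F$. The boundary of each $i$-simplex becomes a small sphere. It is filled in $Z$, with $\Theta$-diameter $\lesssim\eps$, using the non-bottom faces of some $T_a$.

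\smallskip
\emph{Step 4: the second thickening.}
Triangulate $T_a$ so that $H_a$ varies by at most $\eps$ on each simplex, and let $T_a'$ be the $i$-skeleton. Let $S_a$ be the double of $T'_a$ along $\partial T_a$, and let $\beta_a:S_a\to T_a$ be the folding map. As the $i$-skeleton of an $(i+1)$-sphere, $S_a$ is $(i-1)$-connected.

Define $\phi_a:S_a\to E_1$ as follows. On the first copy of $T_a'$ it is the inclusion. On the second it is a map to $Z$ extending the inclusion of $\partial T_a$, with $\|\Theta\phi_a-H_a\beta_a\|\lesssim\eps$. Such a map exists by Step 3, applied to a retraction of $H_a|_{T_a'}$. Let $E_2$ be the thickening of $E_1$ with cells $S_a\times T_a$, and extend $\Theta$ by
\[
\Theta(\theta,t)=H_a(t)+\Theta\phi_a(\theta)-H_a(\beta_a\theta).
\]
By \eqref{eq:H}, we have $d(\Theta,Y)\lesssim\eps$ and $\|g\Theta-\pi\|\lesssim\delta$ on $E_2$.

We claim that \emph{every map $L\to E_2$ with $\dim L<i$ can be homotoped into $Z$ with $\Theta$-tracks of diameter $\lesssim\eps$.} The space $E_2$ is obtained from $Z$ by attaching the polyhedra $W_a=T_a\cup(S_a\times T_a)$ along the graphs $\Gamma_a$ of $\beta_a$ over the second copies. On $W_a$, the map $\Theta$ is $C\eps$-close to $H_a$ of the $T_a$-coordinate. By normal form, it is enough to deform a map $(L,L_0)\to(W_a,\Gamma_a)$ into $\Gamma_a$ relative to $L_0$, moving this coordinate only within simplices.

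First push the map off the open $(i+1)$-simplices of $T_a$. It then has the form $(\theta,t):L\to S_a\times T_a$. Next push $t$ into $T_a'$. Finally, since $S_a$ is $(i-1)$-connected, homotope $\theta$ relative to $L_0$ to the copy of $t$ in the second half of $S_a$. This proves the claim.

\smallskip
\emph{Step 5: conclusion.}
Let $s:X\to E_2$ be given by Lemma \ref{lem:two}, and let $F'$ be a retraction of $\Theta s$ to $Y$. Deform $F'$ linearly to $\Theta s$, then along the fibres of $\pi$ to $F\pi s$, then linearly to $F$. This shows that $F'$ is admissible.

Let $\psi:L\to X$ and $\phi:K\to Y$ satisfy $F'\psi=\phi|_L$, with $\dim K\leq i$. Deform $s\psi$ into $Z$ along a collar by Step 4, and extend over $K$ by Step 3. This gives an extension $\Phi:K\to E_2$ of $s\psi$ with $\|\Theta\Phi-\phi\|\lesssim\eps$. Lemma \ref{lem:two} lifts $\Phi$ to $X$, so $F'$ is $(i,C\eps)$-soft.
\end{proof}

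\begin{proof}[Proof of Theorem \ref{thm:unique}]
Fix bounded complete metrics on $X$ and $Y$. By (N2), a constant map $X\to Y$ is soft with parameter $\diam Y$. Starting from it, we apply Proposition \ref{prop:inv} repeatedly, exchanging the roles of $X$ and $Y$. We obtain maps $f_1:Y\to X$, $f_2:X\to Y$, and so on, and adapted metrics $d_n$ on the target of $f_n$, such that:
\begin{itemize}
\item $d_n$ dominates the fixed metric, and $f_n$ is $2^{-n}$-soft for $d_n$;
\item $f_n$ is $1$-Lipschitz from $d_{n+1}$ to $d_n$;
\item $d_n(f_nf_{n+1},\id)\lesssim2^{-n}$.
\end{itemize}
Both $f_n$ and $f_{n+2}$ are within $C2^{-n}$ of $f_nf_{n+1}f_{n+2}$ for $d_n$. So the even and the odd subsequences converge uniformly. By the third property, their limits are inverse to each other.
\end{proof}

\section{Bi-Lipschitz maps between cones}\label{sec:lip}

We return to the notation of Section \ref{sec:coord}, with no assumption on the weights.

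\subsection{Differentiation}

Let $\RR_0\subset\RR$ be the span of the sequences $(e^{nt})_n$ for $t\in\R$, and put $\UU_0=\exp(\uu\otimes\RR_0)$. For $b\in A$ and $r>0$, let $g\mapsto g^{b,r}$ be the automorphism of $\UU_0$ that sends $e^{nt}\xi$ to $e^{n(rt+\alpha(b))}\xi$ for $\xi\in\uu_\alpha$. For $u\in\UU_0$, the map
\[
\iota(g,a)=(ug^{b,r},\,b+ra)\qquad(g\in\UU_0,\ a\in A)
\]
multiplies the right-hand side of \eqref{eq:dist} by $r$. We call it a \emph{similarity of ratio $r$}.

\begin{Lem}\label{lem:diff}
Let $h:X\to\R^k$ be Lipschitz, let $S\subset\UU_0$ be finite, and let $N,\eps>0$. There is a similarity $\iota$, of some ratio $r$, such that for each $g\in S$ the map $a\mapsto h(\iota(g,a))/r$ is $\eps$-close to an affine map on $[-N,N]^k$.
\end{Lem}
\begin{proof}
For $u\in\UU_0$ and a dyadic cube $Q\subset[0,1]^k$, average the derivative of $h(u,\cdot)$ over each subcube $p$ generations below $Q$. Let $V_Q(u)$ be the variance of these averages. By the Arzel\`a--Ascoli theorem, we can fix $p$ and $\eps'>0$ such that $V_Q(u)<\eps'$ forces $h(u,\cdot)$ to be affine on $Q$ up to $\eps/2N$ times the side of $Q$.

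Let $E_l(u)$ be the squared $L^2$-norm of the conditional expectation of this derivative on the cubes of generation $l$. It is bounded and nondecreasing in $l$. The difference $E_{l+p}(u)-E_l(u)$ is the average of $V_Q(u)$ over the cubes $Q$ of generation $l$.

Let $\mathfrak m$ be a right-invariant mean on the nilpotent group $\UU_0$. Since $\mathfrak m(E_l)$ converges, some cube $Q=b+r[-N,N]^k$ satisfies $\mathfrak m(V_Q)<\eps'/|S|$. By invariance, the function $u\mapsto\sum_{g\in S}V_Q(ug^{b,r})$ has mean $<\eps'$. So it is $<\eps'$ at some $u$, which defines $\iota$.
\end{proof}

\subsection{Rays and commutators}

Let $G'=U'\rtimes A'$ be a second group as in Section \ref{sec:coord}, with $U'$ abelian and $\dim A'=k$. Let $X'$ be one of its cones, and $h':X'\to A'$ the projection. Choose coordinates $x_j$ on $U'$, of weights $\alpha'_j\neq0$. For $p,q\in X'$, put
\begin{align*}
m_j(p,q)&=\max\big(v(x_j(p)-x_j(q)),\ \alpha_j'h'(p),\ \alpha'_jh'(q)\big),\\
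d_j(p,q)&=2m_j(p,q)-\alpha'_jh'(p)-\alpha'_jh'(q).
\end{align*}
These are well defined, and $m_j$ satisfies the ultrametric inequality. Each $d_j$ is a pseudometric, and $d(p,q)\simeq|h'(p)-h'(q)|+\sum_jd_j(p,q)$ by \eqref{eq:dist}.

\begin{Prop}\label{prop:lip}
Suppose that there is a bi-Lipschitz embedding $f:X\to X'$. Then $G$ satisfies condition \textup{(i)} of Theorem \ref{thm:lip}. Moreover, there is a linear isomorphism $L:A\to A'$ such that every nonzero weight of $G$ is a positive multiple of some $\alpha'_jL$.
\end{Prop}
\begin{proof}
Let $\Gamma\subset\UU_0$ be generated by the elements $\exp(e^n\xi)$, where $\xi$ runs through bases of the nonzero weight spaces. Apply Lemma \ref{lem:diff} to $h=h'f$, with finite sets exhausting $\Gamma$, with $N\to\infty$ and with $\eps\to0$. Pull back $h'$, $m_j$ and $d_j$ by the maps $f\iota$. Normalize them so that $h'$ vanishes at the image of $(1,0)$, divide by the ratios, and take an ultralimit.

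We get functions $\bar h,\bar m_j,\bar d_j$ on $\Gamma A\subset X$. They satisfy the same relations as before, and $d\simeq|\bar h(\cdot)-\bar h(\cdot)|+\sum\bar d_j$. The map $\bar h$ is affine on each flat. Flats that differ by a generator share a half-space, so $\bar h(g,a)=La$ for a single linear map $L$.

Subdividing a segment $[a,a']$ and using the ultrametric inequality gives
\begin{equation}\label{eq:seg}
\bar m_j\big((g,a),(g,a')\big)=\max(\alpha'_jLa,\alpha'_jLa').
\end{equation}
So all $\bar d_j$ vanish along $\ker L$, and $L$ is injective.

We claim the following. \emph{Let $z\in\Gamma$ be homogeneous of weight $\gamma$, possibly zero. If $\alpha'_jL$ is not a positive multiple of $\gamma$, then $\bar d_j((g,a),(gz,a))=0$ for all $g$ and $a$.}

Indeed, choose $w\in A$ with $\gamma(w)\geq0$ and $\alpha'_jLw<0$. By \eqref{eq:dist}, the points $(g,a+tw)$ and $(gz,a+tw)$ stay at bounded distance as $t\to+\infty$. So the value of $\bar m_j$ on this pair tends to $-\infty$. By \eqref{eq:seg} and the ultrametric inequality, $\bar m_j((g,a),(gz,a))\leq\alpha'_jLa$, which is the claim.

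If $z$ is a generator, the flats $A$ and $zA$ are distinct. By the claim, its weight is a positive multiple of some $\alpha_j'L$.

Now suppose that (i) fails. There are basis vectors $\xi,\xi'$ with $[\xi,\xi']\neq0$, whose weights $\alpha,\beta$ lie on different rays. Let $\zeta$ be a nonzero iterated bracket of $\xi$ and $\xi'$ of maximal length. Say it involves them $p\geq1$ and $q\geq1$ times. The corresponding commutator of $x=\exp(e^n\xi)$ and $y=\exp(e^n\xi')$ is
\[
z=\exp(e^{(p+q)n}\zeta),
\]
which is homogeneous of weight $\gamma=p\alpha+q\beta$. By symmetry we may assume that $\gamma$ is not a positive multiple of $\beta$. Choose $a$ with $\alpha(a)=1$ and $\beta(a)<1$. Then $\gamma(a)<p+q$, so $(1,a)\neq(z,a)$.

However, every $\bar d_j$ vanishes on this pair of points. If $\alpha'_jL$ is a positive multiple of $\beta$, apply the claim to $z$. Otherwise write $z$ as a word in $x$ and $y$. Over $a$, the letters $x^{\pm1}$ do not move the point, and the letters $y^{\pm1}$ move it by $\bar d_j$-distance $0$ by the claim. This is a contradiction.
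\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lip}]
Assume (i), and choose a linear form $\ell$ on each ray. Since $\uu$ is generated by its nonzero weight spaces, $U$ is the direct product of the subgroups $U_\ell$ belonging to the rays. By \eqref{eq:dist}, $X$ is bi-Lipschitz equivalent to
\[
\Big\{(a,(p_\ell))\in A\times\prod_\ell T_\ell:\ b_\ell(p_\ell)=\ell(a)\text{ for all }\ell\Big\}.
\]
Here $T_\ell$ is the cone of the negatively curved group $U_\ell\rtimes\R$, and $b_\ell$ is its height function. Up to rescaling, $(T_\ell,b_\ell)$ is the universal real tree with a Busemann function \cite[Chapter 1]{Cor14}. So the bi-Lipschitz type of $X$ only depends on the set of rays up to linear isomorphism. This proves sufficiency.

Conversely, suppose that $X$ and $X'$ are bi-Lipschitz equivalent. Then $\dim A=\dim A'$ by \cite{Cor08}. Proposition \ref{prop:lip} gives (i), and a linear isomorphism under which the rays of $G$ are among those of $G'$. By the first part, $X$ is bi-Lipschitz equivalent to the cone of a group with abelian exponential radical and the same rays as $G$. So Proposition \ref{prop:lip} also applies in the opposite direction. The two sets of rays therefore have the same cardinality, and (ii) follows.
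\end{proof}

\end{document}
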